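\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof.\ }}{\hfill$\square$\medskip}
\newcommand{\Ric}{\mathop{\rm Ric}\nolimits}
\newcommand{\vol}{\mathop{\rm vol}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathcal S}
\newcommand{\dd}{{\rm d}}
\newcommand{\ep}{\epsilon}
\newcommand{\ha}{\tfrac12}
\begin{document}
\title{Constant Scalar Curvature on \\ Open Manifolds of Positive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Myers' theorem, a complete Einstein manifold with positive scalar
curvature is compact. We ask whether this remains true if one assumes only
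that the Ricci curvature is positive and the scalar curvature is constant.
The answer is yes in dimension $n\le 3$, and no in every dimension $n\ge 4$.

In dimension 3 we prove a stronger statement. There are universal constants
$\ep,D>0$ such that a complete 3-manifold with nonnegative Ricci curvature and
scalar curvature between $2$ and $2+2\ep$ either has diameter at most $D$, or
is covered by the Riemannian product of a 2-sphere and a line.

We also show that compactness is restored in dimension 4 if the sectional
curvature is nonnegative. In higher dimensions a noncompact example with
nonnegative sectional curvature must have at least cubic volume growth.

\noindent{\bf 2020 MSC classifications:} primary 53C21, secondary 53C20, 53C42.
\end{abstract}

\section{Introduction}
\label{s1}

Let $(M,g)$ be a complete, connected Riemannian $n$-manifold, with Ricci
curvature $\Ric$ and scalar curvature $S$. Myers' theorem bounds the diameter of
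$M$ when $\Ric\ge g$, and so in particular when $g$ is Einstein with $S>0$. A
positive lower bound on $S$ is not enough, even if the sectional curvature is
positive. For $n\ge 3$ this is shown by a strictly convex hypersurface in
$\R^{n+1}$ asymptotic to the cylinder $\Sp^{n-1}\times\R$. Between these two
situations lies the following question.
\medskip

\noindent{\bf Question.} {\it Suppose that $\Ric>0$ and that $S$ is constant. Must
$M$ be compact?}
\medskip

For $n=2$ the metric is Einstein, and the answer is yes. In this paper we
answer the question in all other dimensions. For $n=3$ the answer is yes, and
there is a universal bound for the diameter in terms of $S$. It is enough that
$\Ric\ge 0$ and that $\sup S/\inf S$ is close to 1, provided we exclude
manifolds whose universal cover splits off a line (Theorem \ref{t3main}). For
each $n\ge 4$ the answer is no (Theorem \ref{t4ex}).

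One may then ask the question again with nonnegative sectional curvature as an
extra hypothesis. We show that the answer becomes yes for $n=4$, and that any
counterexample has $\vol B_r\ge cr^3$ for large $r$ (Theorem \ref{t4sec}). We do
not settle this second question for $n\ge 5$.

The reason for the 3-dimensional result can be seen on the cylinder
$\Sp^2\times\R$. In a rotationally symmetric perturbation with constant scalar
curvature the radius of the spheres oscillates, whereas $\Ric\ge 0$ requires it
to be concave. To use this without symmetry, we find one almost totally geodesic
sphere in $M$, perturb it to have constant mean curvature, and move it through
$M$ keeping the mean curvature constant on each sphere. The upper bound on $S$
prevents the spheres from ever degenerating, so a long neck in $M$ can never
close off.

As far as we know, the question has been answered before only under further
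hypotheses. Cheng and Yau \cite{ChYa} proved that a complete noncompact
hypersurface in $\R^{n+1}$ with nonnegative sectional curvature and constant
scalar curvature is a generalized cylinder. For locally conformally flat
metrics, the classification of Zhu \cite{ZhuS} and Carron and Herzlich
\cite{CaHe} reduces the question to the Yamabe equation on $\R^n$, which has no
solutions giving complete metrics with $S>0$ by \cite{CGS}. A related result is
Hamilton's pinching conjecture, proved by Lott \cite{Lott}, Deruelle, Schulze and
Simon \cite{DSS} and Lee and Topping \cite{LeTo}: a complete 3-manifold with
$\Ric\ge cSg\ge 0$ for some $c>0$ is flat or compact. That hypothesis excludes
cylindrical ends pointwise, and ours does not.

Open 3-manifolds with $\Ric\ge 0$ have been much studied. Their topology was
found by Schoen and Yau \cite{ScYa} and Liu \cite{Liu}. If also $S\ge 2$ they have
linear volume growth; see Chodosh, Li and Stryker \cite{CLS}, and Wei, Xu and
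Zhang \cite{WXZ} for the sharp constant. Munteanu and Wang \cite{MuWa} obtain a
sharp bound for the integral of $S$ over large balls when $S$ lies between two
positive constants. These theorems all allow a capped cylinder. Ours shows that
a cap cannot occur when the two constants are close.

The rest of this section collects the results we quote. In \S\ref{s2} we prove
estimates for almost totally geodesic spheres, with constants independent of the
ambient 3-manifold. One of these, a curvature estimate, is left to the appendix.
The 3-dimensional theorem is proved in \S\ref{s3}. Higher dimensions are treated
in \S\ref{s4}, which is independent of \S\ref{s2} and \S\ref{s3}.

\subsection{Surfaces in 3-manifolds}
\label{s11}

Let $X:\Sigma\to M$ be an immersion of a closed surface in a Riemannian
3-manifold, with unit normal $\nu$. Write $B=\nabla\nu$ for the second fundamental
form, $H$ for its trace, $K$ for the Gauss curvature, $\dd A$ for the area form and
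$\Delta={\rm div}\,\nabla$ for the Laplacian. Set
\begin{equation*}
V=|B|^2+\Ric(\nu,\nu).
\end{equation*}
The Gauss equation may be written in either of the forms
\begin{equation}
K=\ha S-\Ric(\nu,\nu)+\det B
=\ha S+\ha H^2-\bigl(\ha|B|^2+\Ric(\nu,\nu)\bigr).
\label{eGauss}
\end{equation}
If $X_t$ is a family of immersions with $\partial_tX_t=f\nu$, then
\begin{equation}
\partial_t(\dd A)=fH\,\dd A\quad\text{and}\quad \partial_tH=-\Delta f-Vf.
\label{eVar}
\end{equation}

We need the following form of the Bol--Fiala isoperimetric inequality
\cite[\S 2.2]{BuZa}.

\begin{thm} Let $U$ be a smooth closed disc in a Riemannian surface, with area
$|U|$ and boundary length $L$. Let $\kappa\in\R$ and
$\omega=\int_U\max(K-\kappa,0)\,\dd A$. Then
$L^2\ge(4\pi-2\omega)|U|-\kappa|U|^2$.
\label{tBol}
\end{thm}

Our first sphere will be one of Gromov's {\it $\mu$-bubbles} \cite{Grom}. The
existence theorem and the variational formulae are in Zhu \cite[\S 2]{ZhuJ} and
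Chodosh and Li \cite[\S 3]{ChLi}.

\begin{thm} Let $N$ be a compact, connected Riemannian $3$-manifold whose boundary
is the disjoint union of two nonempty closed surfaces $\partial_-N$ and
$\partial_+N$. Let $h$ be a smooth function on the interior of $N$, tending to
$+\infty$ at $\partial_-N$ and to $-\infty$ at $\partial_+N$. Then the interior
of $N$ contains a nonempty closed embedded surface $\Sigma$, with unit normal
$\nu$, on which $H=h$ and
\begin{equation*}
\int_\Sigma(V+\partial_\nu h)\phi^2\,\dd A\le\int_\Sigma|\nabla\phi|^2\,\dd A
\quad\text{for all }\phi\in C^\infty(\Sigma).
\end{equation*}
\label{tMu}
\end{thm}

\subsection{Manifolds of nonnegative curvature}
\label{s12}

Let $(M,g)$ be a complete, connected $n$-manifold, fix $p\in M$, and write $B_r$
for the ball of radius $r$ about $p$. Suppose first that $\Ric\ge 0$. If $M$ has
two ends, then it is isometric to $N\times\R$ with $N$ compact, by the splitting
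theorem of Cheeger and Gromoll \cite{ChGr1}. Also, by Cheeger and Colding
\cite[Th.~6.33]{ChCo}, for each $r>0$ there is a smooth $\phi_r:M\to[0,1]$ with
\begin{equation}
\phi_r=1\text{ on }B_r,\quad {\rm supp}\,\phi_r\subset B_{2r}\quad\text{and}\quad
|\Delta\phi_r|\le C(n)r^{-2}.
\label{eCut}
\end{equation}

Now suppose the sectional curvature is nonnegative. If $M$ is noncompact there
is a ray $\gamma$ starting at $p$. Its {\it Busemann function}
$b(x)=\lim_{s\to\infty}\bigl(s-d(x,\gamma(s))\bigr)$ is convex and 1-Lipschitz,
with $b(p)=0$ and $|\nabla b|=1$ almost everywhere \cite{ChGr2}. By Greene and Wu
\cite{GrWu}, on any compact set a convex Lipschitz function is the uniform limit
of smooth, uniformly Lipschitz functions $w_j$ with $\nabla^2w_j\ge-g/j$.
Finally, rescaling the main theorem of Petrunin \cite{Petr} gives
\begin{equation}
\int_{B_r}S\,\dd V_g\le C(n)\,r^{n-2}\quad\text{for all }r>0.
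\label{ePet}
\end{equation}
Thus $\vol B_r=O(r^{n-2})$ if $S$ is a positive constant. This volume bound has
recently been proved assuming only $\Ric\ge 0$ and $S\ge 1$
\cite{Anto,Ge,KoZh}, but we shall not need the extension.

\section{Spheres of small energy}
\label{s2}

Throughout this section $(M,g)$ is a complete, connected 3-manifold with
\begin{equation}
\Ric\ge 0\quad\text{and}\quad 2\le S\le 2+2\ep,
\label{eHyp}
\end{equation}
where $0<\ep\le 1/10$. Then $0\le\Ric\le 3g$. The plane orthogonal to a unit
vector $v$ has curvature $\ha S-\Ric(v,v)$, so all sectional curvatures lie in
$[-2,2]$. We make no assumption on the injectivity radius.

We shall show that a sphere on which $V$ is small in $L^1$ behaves like a slice of
the round cylinder. We bound its area in \S\ref{s21}, its isoperimetric constant in
\S\ref{s22}, and the inverse of its Jacobi operator in \S\ref{s23}. None of the
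constants depend on $(M,g)$ or $\ep$.

\subsection{Estimating the area}
\label{s21}

\begin{dfn} A {\it sphere} in $M$ is a smooth immersion $X:\Sp^2\to M$ together
with a choice of unit normal. We give $\Sp^2$ the induced metric, and take all
integrals and norms with respect to it. The {\it area} of the sphere is written
$A$, and its {\it energy} is $E=\int V\,\dd A$.
\end{dfn}

As $V\ge|B|^2\ge\ha H^2$, we have
\begin{equation}
\int H^2\,\dd A\le 2E.
\label{eH2}
\end{equation}

\begin{lem} Every sphere in $M$ satisfies
\begin{equation}
A-4\pi\le E\le 2(A-4\pi)+2\ep A+\int H^2\,\dd A.
\label{eGB}
\end{equation}
If $E\le 1/10$, then $3\pi\le A\le 5\pi$.
\label{lArea}
\end{lem}

\begin{proof} Since $\Ric\ge 0$, the quantity $\ha|B|^2+\Ric(\nu,\nu)$ lies between
$\ha V$ and $V$. By \eqref{eGauss} and the Gauss--Bonnet theorem its integral is
$\ha\int(S+H^2)\,\dd A-4\pi$. Together with \eqref{eHyp} this gives \eqref{eGB}.
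The left hand inequality gives $A\le 4\pi+E$. The right hand one and \eqref{eH2}
give $(1+\ep)A\ge 4\pi-E$. The last statement follows.
\end{proof}

\subsection{A uniform isoperimetric inequality}
\label{s22}

\begin{prop} On a sphere with $E\le 1/10$ the following hold.
\begin{itemize}
\item[{\rm(a)}] Every domain $\Omega$ with smooth boundary satisfies
$|\partial\Omega|^2\ge 3\min\bigl(|\Omega|,A-|\Omega|\bigr)$.
\item[{\rm(b)}] Every intrinsic ball of radius $r\le 1$ has area at least
$\frac34r^2$, and the intrinsic diameter is at most $42$.
\item[{\rm(c)}] Every smooth function $\phi$ satisfies
$\max\phi-\min\phi\le 4\Vert\Delta\phi\Vert_{L^2}$.
\end{itemize}
\label{pIso}
\end{prop}

\begin{proof} By \eqref{eGauss} we have $K-(1+\ep)\le\ha|B|^2$. So we may apply
Theorem \ref{tBol} with $\kappa=1+\ep$ and $\omega\le\ha E$. For a disc $U$ with
$|U|\le\ha A\le\frac52\pi$ it gives
\begin{equation*}
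|\partial U|^2\ge\bigl(4\pi-\tfrac1{10}-\tfrac{11}{4}\pi\bigr)|U|\ge 3|U|.
\end{equation*}
Each component of $\partial\Omega$ bounds a disc $U_j$ with $|U_j|\le\ha A$. Away
from $\partial\Omega$, the indicator function of $\Omega$ agrees modulo 2 with the sum
of the indicator functions of the $U_j$, up to a constant. Hence either $\Omega$ or
its complement lies in $\bigcup_jU_j$, up to a null set. Therefore
\begin{equation*}
3\min\bigl(|\Omega|,A-|\Omega|\bigr)\le\sum\nolimits_j|\partial U_j|^2\le|\partial\Omega|^2,
\end{equation*}
proving (a). By approximation, (a) also holds for sets of finite perimeter.

Let $a(r)$ be the area of the ball of radius $r$ about a given point. By (a) and
the coarea formula, $a'\ge(3a)^{1/2}$ almost everywhere while $a\le\ha A$. Thus
$a(r)\ge\frac34r^2$ for $r\le 1$. If the diameter is $\ell$ there are at least
$\ell/2$ disjoint unit balls, so $\frac38\ell\le 5\pi$. This proves (b).

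For (c) we use the level set argument of Talenti \cite{Tale}. Suppose $\phi$ is not
constant. Choose $m$ so that $\{\phi>m\}$ and $\{\phi<m\}$ both have area at most
$\ha A$, and let $\mu(s)$ be the area of $\{\phi>s\}$. For almost every
$s\in(m,\max\phi)$, part (a), the Cauchy--Schwarz inequality and the divergence
theorem give
\begin{equation*}
3\mu(s)\le\int_{\{\phi=s\}}|\nabla\phi|\cdot\int_{\{\phi=s\}}|\nabla\phi|^{-1}
\le\Vert\Delta\phi\Vert_{L^2}\,\mu(s)^{1/2}\cdot\bigl(-\mu'(s)\bigr).
\end{equation*}
So $-(\mu^{1/2})'\ge\frac32\Vert\Delta\phi\Vert_{L^2}^{-1}$. As $\mu$ is
nonincreasing, integration gives
\begin{equation*}
\max\phi-m\le\tfrac23(\ha A)^{1/2}\Vert\Delta\phi\Vert_{L^2}
\le 2\Vert\Delta\phi\Vert_{L^2}.
\end{equation*}
Applying the same argument to $-\phi$ completes the proof.
\end{proof}

\subsection{A uniform bound for the Jacobi operator}
\label{s23}

To use Proposition \ref{pIso}(c) we need $V$ to be small in $L^2$, and not only in
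$L^1$. This is provided by the next theorem, which is a version of the small
curvature estimate of Choi and Schoen \cite{ChSc}. It is proved in the appendix.

\begin{thm} There is a universal constant $\delta\in(0,10^{-4}]$ such that every
sphere in $M$ with $E\le\delta$ and $|\nabla H|\le 1$ satisfies $|B|\le 1$.
\label{tCurv}
\end{thm}

We fix this $\delta$ from now on. For a sphere as in the theorem we have
$0\le V\le 4$, and so
\begin{equation}
\Vert V\Vert_{L^2}\le 2E^{1/2}\le 1/50.
\label{eV2}
\end{equation}
Write $\bar f=A^{-1}\int f\,\dd A$ for the mean value of a function $f$.

\begin{prop} Let $W$ be a smooth function on a sphere with $E\le 1/10$, and suppose
$\Vert W\Vert_{L^2}\le 1/20$. Then the map
\begin{equation*}
(f,\lambda)\longmapsto\bigl(\Delta f+Wf+\lambda,\ \bar f\,\bigr)
\end{equation*}
is an isomorphism $C^{2,1/2}(\Sp^2)\times\R\to C^{0,1/2}(\Sp^2)\times\R$. If $f$ is
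smooth and $\Delta f+Wf+\lambda=\psi$, then
\begin{equation}
\sup|f-\bar f|\le 5\Vert\psi\Vert_{L^2}+\tfrac14|\bar f|.
\label{eLin}
\end{equation}
\label{pLin}
\end{prop}

\begin{proof} Since $\Delta f$ has mean value zero, it is the $L^2$ projection of
$\psi-Wf$ to the functions of mean value zero. By Proposition \ref{pIso}(c),
\begin{equation*}
\sup|f-\bar f|\le 4\Vert\psi-Wf\Vert_{L^2}
\le 4\Vert\psi\Vert_{L^2}+\tfrac15\bigl(|\bar f|+\sup|f-\bar f|\bigr),
\end{equation*}
which rearranges to \eqref{eLin}. An element of the kernel is smooth, and so is
zero by \eqref{eLin}. The map is an isomorphism when $W=0$, and the term $Wf$ is a
compact perturbation. So the map is Fredholm of index zero, and hence an
isomorphism.
\end{proof}

\section{Compactness in dimension 3}
\label{s3}

Let $(M,g)$ be a complete, connected, simply connected 3-manifold satisfying
\eqref{eHyp}, where we now fix
\begin{equation*}
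\ep=\delta/4000\quad\text{and}\quad D=3+20\pi/\ep.
\end{equation*}
We shall show that if the diameter of $M$ exceeds $D$, then $M$ is diffeomorphic to
$\Sp^2\times\R$. There are three steps. In \S\ref{s32} we find a sphere with small
energy and nearly constant mean curvature. In \S\ref{s33} we deform it to have
constant mean curvature, and in \S\ref{s34} we move it along $M$. The two
deformations come from a single existence result, which we prove first.

The local construction of constant mean curvature spheres, and its combination with
the Gauss--Bonnet theorem, are familiar from rigidity theorems such as that of Bray,
Brendle and Neves \cite{BBN}. There the starting sphere minimizes area, and only a
lower bound on $S$ is used. Here it is the upper bound on $S$, through the right hand
inequality in \eqref{eGB}, which controls the family for all time.

\subsection{An existence result for families of spheres}
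\label{s31}

We consider two cases at once.
\begin{itemize}
\item[(i)] $I=[0,1]$, $k=0$, and $h: M\to\R$ is smooth with $|h|\le\ep$ and
$|\nabla h|\le\ep$.
\item[(ii)] $I=[0,\infty)$, $k=1$ and $h=0$.
\end{itemize}

\begin{dfn} Let $X_t$ be a smooth family of spheres, for $t$ in a subinterval of $I$
containing 0. We call it {\it admissible} if $E<\delta$ for all $t$, and there are
functions $f=f_t$ on $\Sp^2$ and constants $c(t)$ with
\begin{equation}
\partial_tX_t=f\nu,\qquad H=(1-t)\,h\circ X_t+c(t),\qquad \int f\,\dd A=4\pi k.
\label{eAdm}
\end{equation}
\end{dfn}

Each sphere in an admissible family has $|\nabla H|\le\ep$, so all the results of
\S\ref{s2} apply to it. Differentiating the second equation of \eqref{eAdm} and using
\eqref{eVar} gives
\begin{equation}
\Delta f+Wf+c'=h\circ X_t,\quad\text{where}\quad W=V+(1-t)\partial_\nu h.
\label{eLapse}
\end{equation}
Since $A^{1/2}\le 4$, equation \eqref{eV2} shows that
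$\Vert W\Vert_{L^2}\le 1/50+4\ep\le 1/20$. In case (i) we have $\bar f=0$, and in case
(ii) we have $\bar f=4\pi/A\in[\frac45,\frac43]$. Therefore \eqref{eLin} gives
\begin{equation}
|f|\le 20\ep\ \text{ in case (i),}\qquad \ha\le f\le 2\ \text{ in case (ii).}
\label{eSpeed}
\end{equation}

\begin{prop} Let $X_0$ be a sphere with $E<\delta$ on which $H-h\circ X_0$ is
constant. Suppose that $E\le\ha\delta$ along every admissible family starting at
$X_0$. Then there is an admissible family starting at $X_0$ and defined on all of $I$.
\label{pCont}
\end{prop}

\begin{proof} We first solve \eqref{eAdm} for a short time. Let $t_0\in I$, and let
$Y$ be a sphere with $E<\delta$ and $H=(1-t_0)h\circ Y+c_0$. For small
$\phi\in C^{2,1/2}(\Sp^2)$ let $Y_\phi=\exp_Y(\phi\nu)$. Let $v(\phi)$ be the signed
volume swept out by the immersions $Y_{s\phi}$ for $s\in[0,1]$. Consider the equations
\begin{equation*}
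H(Y_\phi)-(1-t)\,h\circ Y_\phi-c=0,\qquad v(\phi)=4\pi k\,(t-t_0).
\end{equation*}
Their linearization in $(\phi,c)$ at $(0,c_0)$ and $t=t_0$ is
\begin{equation*}
(f,\lambda)\longmapsto\bigl(-\Delta f-Wf-\lambda,\ A\bar f\,\bigr),
\end{equation*}
with $W$ as in \eqref{eLapse}. This is an isomorphism by Proposition \ref{pLin}.

By the implicit function theorem there is a locally unique solution
$(\phi_t,c(t))$ for $t$ on both sides of $t_0$, and it is smooth by elliptic regularity.
There is a unique reparametrization of the spheres $Y_{\phi_t}$, equal to the identity
at $t_0$, which makes the velocity normal. The derivative of $v(\phi_t)$ is the integral
of the normal speed. So \eqref{eAdm} has a unique solution near $t_0$ passing through
$Y$.

It follows that there is a maximal admissible family starting at $X_0$. Suppose it is
not defined on all of $I$. Then its domain is $[0,T)$ for some $T\in I$. By
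\eqref{eSpeed} the spheres stay in a compact subset of $M$. As $|B|\le 1$, they are
locally graphs over discs of a fixed size with bounded $C^2$ norm, and $c(t)$ is
bounded. Elliptic estimates for the second equation of \eqref{eAdm} then bound all
covariant derivatives of $B$. Integrating \eqref{eLapse} bounds $c'$, and elliptic
estimates for \eqref{eLapse} bound all derivatives of $f$.

The induced metrics have time derivative $2fB$. So they stay uniformly equivalent, and
$X_t$ converges smoothly as $t\to T$ to an immersion $X_T$. By hypothesis $X_T$ has
$E\le\ha\delta$. Applying the first part of the proof at $t_0=T$ extends the family to
$T$, contradicting maximality.
\end{proof}

\subsection{Finding a sphere of small energy}
\label{s32}

The use of $\mu$-bubbles to cut across a long 3-manifold with $\Ric\ge 0$ and positive
scalar curvature goes back to \cite{CLS}. We need a cross-section of small energy.

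\begin{prop} Suppose $M$ contains points $p,q$ with $d(p,q)>D$. Then there exist a
function $h$ as in case {\rm(i)} and a sphere $X_0$ with $H=h\circ X_0$ and $E\le\ep$.
\label{pBubble}
\end{prop}

\begin{proof} Put $\sigma=\ep/5$, so that $D=3+4\pi/\sigma$. Smoothing the distance from
$p$ gives a smooth function $\rho$ with $|\rho-d(p,\cdot)|\le 1$ and
$|\nabla\rho|\le 2$. Choose $\rho_0\in(1+2\pi/\sigma,\,2+2\pi/\sigma)$ such that
$\rho_0\pm 2\pi/\sigma$ are regular values of $\rho$. Both values lie between
$\rho(p)$ and $\rho(q)$. So the compact set $\{|\rho-\rho_0|\le 2\pi/\sigma\}$ has a
component $N$ on which $\rho$ takes both values. Where $|\rho-\rho_0|<2\pi/\sigma$,
define
\begin{equation*}
\vartheta=\tfrac14\sigma(\rho-\rho_0)\quad\text{and}\quad h_0=-2\sigma\tan\vartheta.
\end{equation*}
Then $|\nabla\vartheta|\le\ha\sigma$ and $|\nabla h_0|\le\sigma^2+\frac14h_0^2$.

Apply Theorem \ref{tMu} to $N$ and $h_0$, and let $\Sigma$ be a component of the
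resulting surface. It is orientable, as $M$ is. Define its area $A$ and energy $E$ as
for spheres. Taking $\phi$ to be the indicator function of $\Sigma$, and using $H=h_0$
and \eqref{eH2}, we get
\begin{equation*}
E\le\int_\Sigma|\nabla h_0|\,\dd A\le\sigma^2A+\ha E,\quad\text{so that}\quad
E\le 2\sigma^2A.
\end{equation*}
By \eqref{eGauss} we have $K\ge 1-V$, and so
$2\pi\chi(\Sigma)\ge(1-2\sigma^2)A>0$. Hence $\Sigma$ is a sphere, $A\le 5\pi$ and
$E\le 10\pi\sigma^2\le\ep$.

The mean value of $h_0^2$ on $\Sigma$ is at most $2E/A\le 4\sigma^2$. So
$|\vartheta|\le\pi/4$ at some point of $\Sigma$. By Proposition \ref{pIso}(b),
$\vartheta$ varies by at most $21\sigma$ on $\Sigma$. Therefore $|\vartheta|\le\pi/3$
and $|h_0|<4\sigma$ on all of $\Sigma$.

Choose a smooth $\tau:\R\to[-5\sigma,5\sigma]$ with $0\le\tau'\le 1$, such that
$\tau(s)=s$ for $|s|\le 4\sigma$ and $\tau'(s)=0$ for $|s|\ge 5\sigma$. Then $\tau(h_0)$
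extends by constants to a smooth function $h$ on $M$. It agrees with $h_0$ on $\Sigma$,
and satisfies $|h|\le 5\sigma=\ep$ and $|\nabla h|\le 8\sigma^2\le\ep$.
\end{proof}

\subsection{Making the mean curvature constant}
\label{s33}

\begin{prop} Suppose $M$ contains points $p,q$ with $d(p,q)>D$. Then $M$ contains a
sphere of constant mean curvature with $|H|\le 3\ep$, $A\le 4\pi+3\ep$ and $E<\delta$.
\label{pCMC}
\end{prop}

\begin{proof} Take $h$ and $X_0$ from Proposition \ref{pBubble}, and consider an
admissible family in case (i) starting at $X_0$. Then $c(0)=0$, and $A(0)\le 4\pi+\ep$ by
\eqref{eGB}. Using \eqref{eVar}, \eqref{eH2} and \eqref{eSpeed} we find
\begin{equation*}
|A'|\le 20\ep\int|H|\,\dd A\le 20\ep\,(2EA)^{1/2}\le 2\ep.
\end{equation*}
Taking the mean value of \eqref{eLapse} gives
\begin{equation*}
|c'|\le\ep+20\ep\,A^{-1/2}\Vert W\Vert_{L^2}\le 2\ep.
\end{equation*}
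Hence $|H|\le 3\ep$ and $A\le 4\pi+3\ep$ along the family. So by \eqref{eGB},
\begin{equation*}
E\le 6\ep+10\pi\ep+45\pi\ep^2\le 40\ep\le\ha\delta.
\end{equation*}
By Proposition \ref{pCont} the family exists for $t\in[0,1]$, and $X_1$ is the sphere we
want.
\end{proof}

\subsection{Sweeping out the manifold}
\label{s34}

The next proposition is the main estimate. Its point is that the bound does not
deteriorate with the distance travelled.

\begin{prop} Let $X_t$ be an admissible family in case {\rm(ii)}, with $|H|\le 3\ep$ and
$A\le 4\pi+3\ep$ at $t=0$. Then $E\le\ha\delta$ for all $t$.
\label{pMain}
\end{prop}

\begin{proof} Here $H=c(t)$ depends only on $t$. Equations \eqref{eVar} and \eqref{eAdm}
give $A'=4\pi H$, and integrating \eqref{eLapse} gives $AH'=-\int Vf\,\dd A$. As
$V\ge 0$, we deduce from \eqref{eSpeed} that
\begin{equation}
A'=4\pi H\quad\text{and}\quad -\frac{2E}{A}\le H'\le-\frac{E}{2A}\le 0.
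\label{eODE}
\end{equation}
So $H$ is nonincreasing. The domain of the family thus consists of an initial interval on
which $H>0$, followed by an interval on which $H\le 0$. Either may be empty.

We first bound the area. Let $a=\max(A-4\pi,0)$, so that $a\le E$ by \eqref{eGB}. On the
first interval, \eqref{eODE} and $A\le 5\pi$ give
\begin{equation*}
(H^2)'\le-\frac{aH}{5\pi}=-\frac{(a^2)'}{40\pi^2}\,.
\end{equation*}
Therefore $a^2\le 9\ep^2+360\pi^2\ep^2\le(60\ep)^2$ there. On the second interval $A$ is
nonincreasing, so $a\le 60\ep$ for all $t$. Since $A\ge 3\pi$, the right hand inequality
in \eqref{eGB} now gives
\begin{equation}
E\le Ay,\quad\text{where}\quad y=H^2+15\ep.
\label{eEy}
\end{equation}

It remains to bound $y$. We have $|H|\le 3\ep$ on the first interval, and also at the
initial point $t_1$ of the second. For $t\ge t_1$, equations \eqref{eODE} and \eqref{eEy}
give
\begin{equation*}
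y'=2|H|\,|H'|\le 4|H|\,y=-\pi^{-1}A'\,y.
\end{equation*}
Thus $ye^{A/\pi}$ is nonincreasing for $t\ge t_1$. But $3\pi\le A\le 5\pi$ by Lemma
\ref{lArea}. Hence $y\le e^2(9\ep^2+15\ep)\le 120\ep$ for all $t$, and \eqref{eEy} gives
$E\le 600\pi\ep\le 2000\ep=\ha\delta$.
\end{proof}

We can now prove our main result.

\begin{thm} There are universal constants $\ep,D>0$ with the following property. Let
$(M,g)$ be a complete, connected Riemannian $3$-manifold with $\Ric\ge 0$ and
$2\le S\le 2+2\ep$. Then the universal cover of $M$ either is compact with diameter at
most $D$, or is isometric to $N\times\R$ for a surface $N$ diffeomorphic to $\Sp^2$.
\label{t3main}
\end{thm}

\begin{proof} We may assume that $M$ is simply connected and contains two points at
distance more than $D$. Let $X_0$ be the sphere of Proposition \ref{pCMC}. By
Propositions \ref{pCont} and \ref{pMain}, it is the start of an admissible family in case
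(ii) defined for all $t\ge 0$.

Reversing the normal of $X_0$ changes the sign of $H$, and leaves $A$ and $E$ unchanged.
So we obtain a second family moving in the opposite direction. By the two-sided local
existence and uniqueness in the proof of Proposition \ref{pCont}, the two families join
to give a smooth map $\Phi:\Sp^2\times\R\to M$, with $\Phi(\cdot,t)=X_t$.

Now $\Phi^*g=f^2\dd t^2+X_t^*g$, and $f\ge\ha$ by \eqref{eSpeed}. So $\Phi$ is a local
diffeomorphism. The metric $\Phi^*g$ is complete, as $t$ is a proper Lipschitz function
for it. Hence $\Phi$ is a covering map, and so a diffeomorphism. Thus $M$ has two ends,
and is isometric to $N\times\R$ by \S\ref{s12}. The surface $N$ is compact and simply
connected, and so is diffeomorphic to $\Sp^2$.
\end{proof}

\begin{cor} Let $(M,g)$ be a complete, connected Riemannian $3$-manifold with
$\Ric\ge 0$ and constant scalar curvature $S$. Then either $g$ is flat, or $M$ is covered
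by a round cylinder $\Sp^2\times\R$, or $S>0$ and $M$ is compact with diameter at most
$D(2/S)^{1/2}$. In particular, $M$ is compact if $\Ric>0$ at some point.
\label{c3}
\end{cor}

\begin{proof} If $S=0$ then $\Ric=0$, and $g$ is flat. Otherwise, rescale so that $S=2$
and apply Theorem \ref{t3main}. In the product case $N$ has Gauss curvature 1. The Ricci
tensors of a flat metric and of a cylinder have a zero eigenvalue at every point.
\end{proof}

Some restriction on $\sup S/\inf S$ is necessary in Theorem \ref{t3main}. Attach a unit
hemisphere to the half-cylinder $\Sp^2\times[0,\infty)$, and smooth the join. This gives
complete metrics on $\R^3$ with nonnegative sectional curvature and with $\sup S/\inf S$
arbitrarily close to 3.

\section{Higher dimensions}
\label{s4}

We now turn to $n\ge 4$. In \S\ref{s41} we show that the last statement of Corollary
\ref{c3} fails in each such dimension. In \S\ref{s42} we show that it still holds for
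$n=4$ if the sectional curvature is nonnegative.

\subsection{Positive Ricci curvature}
\label{s41}

In the examples we replace the line in $\Sp^2\times\R$ by a plane. The spheres may then
be slightly larger near the origin than at infinity, and the scalar curvature lost in
this way is made up by curving the plane.

\begin{thm} For every $n\ge 4$ there is a complete metric on $\R^2\times\Sp^{n-2}$ with
$\Ric>0$, constant scalar curvature and quadratic volume growth.
\label{t4ex}
\end{thm}

\begin{proof} Let $m=n-2\ge 2$, let $(t,\theta)$ be polar coordinates on $\R^2$, and let
$g_m$ be the unit round metric on $\Sp^m$. Consider
\begin{equation*}
g=\dd t^2+f(t)^2\dd\theta^2+\varphi(t)^2g_m.
\end{equation*}
This is a complete smooth metric provided $\varphi$ is smooth, even and positive, and $f$
is smooth and odd with $f'(0)=1$ and $f>0$ for $t>0$. The eigenvalues of $\Ric$ in the
$t$, $\theta$ and $\Sp^m$ directions are
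\begin{gather*}
R_1=-\frac{f''}{f}-m\frac{\varphi''}{\varphi}\,,\qquad
R_2=-\frac{f''}{f}-m\frac{f'\varphi'}{f\varphi}\,,\\
R_3=(m-1)\frac{1-(\varphi')^2}{\varphi^2}-\frac{\varphi''}{\varphi}
-\frac{f'\varphi'}{f\varphi}\,.
\end{gather*}
Define
\begin{equation*}
Q=\frac{m(m-1)}{2}\Bigl(1-\frac{1-(\varphi')^2}{\varphi^2}\Bigr)
\quad\text{and}\quad P=Q+m\frac{\varphi''}{\varphi}\,.
\end{equation*}
Then $S=R_1+R_2+mR_3$ equals $m(m-1)$ if and only if
\begin{equation}
(\varphi^mf')'=-\varphi^mPf.
\label{eEx}
\end{equation}
When this holds, we have
\begin{equation}
R_1=Q+m\frac{f'\varphi'}{f\varphi}\quad\text{and}\quad R_2=P.
\label{eR12}
\end{equation}

Let $u(t)=(1+t^2/100)^{-2}$. Differentiating shows that $|u'|\le tu/25$ and
$|u''|\le u/20$ for $t\ge 0$. Set $\varphi=1+\sigma u$, where $\sigma\in(0,\ha]$ will be
small, and write $C$ for constants depending only on $m$. As $1-(1+x)^{-2}\ge x$ for
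$x\in[0,\ha]$, we get
\begin{equation*}
\ha m\sigma u\le Q\le C\sigma u\quad\text{and}\quad
\tfrac{9}{20}m\sigma u\le P\le C\sigma u.
\end{equation*}

Let $f$ be the solution of the linear equation \eqref{eEx} with $f(0)=0$ and $f'(0)=1$.
It is odd, since $\varphi$ and $P$ are even. Suppose $|f'-1|\le\frac13$ on $[0,T]$. Then
$0\le f\le 2t$ on this interval. Integrating \eqref{eEx} and using
$\int_0^\infty tu\,\dd t<\infty$ gives $|f'-1|\le C\sigma$ on $[0,T]$, with $C$
independent of $T$. So when $\sigma$ is small, $|f'-1|\le\frac13$ for all $t\ge 0$.
Thus $g$ is complete, with quadratic volume growth and $S=m(m-1)$.

Moreover $0<f'/f\le 2/t$, and so $|f'\varphi'/f\varphi|\le 2\sigma u/25$. From
\eqref{eR12} we see that $R_1,R_2\ge\frac25m\sigma u$. Also $R_3\ge m-1-C\sigma$. These
bounds extend to $t=0$ by continuity, so $\Ric>0$ everywhere for small $\sigma$.
\end{proof}

The diameter bound of Corollary \ref{c3} also fails for $n\ge 4$, as one sees from the
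product of a unit $\Sp^{n-2}$ with a large round $\Sp^2$.

\subsection{Nonnegative sectional curvature}
\label{s42}

When $S$ is constant the contracted Bianchi identity gives ${\rm div}\Ric=0$. Hence
\begin{equation*}
{\rm div}\bigl(\Ric(\nabla w)\bigr)=\langle\Ric,\nabla^2w\rangle
\end{equation*}
for smooth $w$. Operators of this kind were introduced by Cheng and Yau \cite{ChYa}. If
$\Ric\ge 0$ then convex functions are subsolutions. We shall prove a Liouville theorem
for them, using the fact that by Bochner's formula cut-off functions have unusually small
energy for this operator.

\begin{lem} Let $(M,g)$ have $\Ric\ge 0$ and constant scalar curvature. Let $w$ be convex
and Lipschitz, and let $\zeta\ge 0$ be Lipschitz with compact support. Then
$\int_M\Ric(\nabla w,\nabla\zeta)\,\dd V_g\le 0$.
\label{lSub}
\end{lem}

\begin{proof} Take the approximations $w_j$ of \S\ref{s12} near the support of $\zeta$.
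Then
\begin{equation*}
\int_M\Ric(\nabla w_j,\nabla\zeta)\,\dd V_g
=-\int_M\zeta\,\langle\Ric,\nabla^2w_j\rangle\,\dd V_g
\le\frac{S}{j}\int_M\zeta\,\dd V_g.
\end{equation*}
As $\nabla w_j\to\nabla w$ weakly in $L^2$, the lemma follows on letting $j\to\infty$.
\end{proof}

\begin{thm} Let $(M,g)$ be a complete, connected Riemannian $n$-manifold with nonnegative
sectional curvature and constant scalar curvature, and suppose $\Ric>0$ at some point. If
$M$ is noncompact, then there is $c>0$ with $\vol B_r\ge cr^3$ for all large $r$.
Consequently $M$ is compact if $n\le 4$.
\label{t4sec}
\end{thm}

\begin{proof} Suppose $M$ is noncompact, and let $b$ be the Busemann function of a ray
from $p$. Let $\psi(s)=\log(1+e^s)$, so that $\psi>0$, $0<\psi'<1$ and $\psi''>0$. Then
$w=\psi(b)$ is convex and Lipschitz, and $0<w\le 1+2r$ on $B_{2r}$. Let $\phi=\phi_r$ be
as in \eqref{eCut}, and define
\begin{gather*}
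F_r=\int_M\phi^2\psi''(b)\Ric(\nabla b,\nabla b)\,\dd V_g,\\
J_r=\int_M\phi^2\Ric(\nabla w,\nabla w)\,\dd V_g,\qquad
P_r=\int_M\Ric(\nabla\phi,\nabla\phi)\,\dd V_g.
\end{gather*}

Apply Lemma \ref{lSub} to $b$ with $\zeta=\phi^2\psi'(b)$, and to $w$ with
$\zeta=\phi^2w$. Using the Cauchy--Schwarz inequality for the nonnegative form $\Ric$, we
obtain
\begin{align*}
F_r&\le-2\int_M\phi\Ric(\nabla w,\nabla\phi)\,\dd V_g\le 2(J_rP_r)^{1/2},\\
J_r&\le-2\int_M\phi w\Ric(\nabla w,\nabla\phi)\,\dd V_g\le 2(1+2r)(J_rP_r)^{1/2}.
\end{align*}
Hence $F_r\le 4(1+2r)P_r$. By Bochner's formula, \eqref{eCut} and the Bishop--Gromov
inequality,
\begin{equation*}
P_r=\int_M\bigl((\Delta\phi)^2-|\nabla^2\phi|^2\bigr)\,\dd V_g\le C(n)\,r^{-4}\vol B_r.
\end{equation*}
So $F_r\le C(n)\,r^{-3}\vol B_r$ for $r\ge 1$.

On the other hand $\Ric>0$ on a nonempty open set, and $|\nabla b|=1$ almost everywhere.
Therefore $F_r$ is bounded below by a positive constant for large $r$. This proves that
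$\vol B_r\ge cr^3$. Finally, $S$ is a positive constant, so $\vol B_r=O(r^{n-2})$ by
\eqref{ePet}. Thus $n\ge 5$.
\end{proof}

The examples of Theorem \ref{t4ex} have quadratic volume growth, so the hypothesis on the
sectional curvature cannot be replaced by $\Ric>0$. We expect that Theorem \ref{t4sec}
gives the correct conclusion, compactness, for $n\ge 5$ as well, but the argument above
does not reach this case.

\appendix
\section{Appendix. The curvature estimate}
\label{A}

Here we prove Theorem \ref{tCurv}. We have a bound for the curvature of $M$, but none for
its derivatives or for the injectivity radius. We therefore work in harmonic coordinates
on a tangent space, and take the necessary lower bound for area from Proposition
\ref{pIso}.
\medskip

\noindent{\bf Theorem \ref{tCurv}}\ {\it There is a universal constant
$\delta\in(0,10^{-4}]$ such that every sphere in $M$ with $E\le\delta$ and
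$|\nabla H|\le 1$ satisfies $|B|\le 1$.}

\begin{proof} Let $X$ be a sphere with $E\le 1/10$ and $|\nabla H|\le 1$. Suppose that
$|B|$ attains a maximum $\Lambda>1$ at $x\in\Sp^2$. We shall bound $E$ below by a
universal positive constant.

Replace $g$ by $\Lambda^2g$. This does not change $\int|B|^2\dd A$. In the new metric,
the sectional curvatures of $M$ lie in $[-2,2]$, and $|\nabla H|\le 1$. Also $|B|\le 1$
with equality at $x$, and so $|K|\le 3$. By Proposition \ref{pIso}(b) and scaling,
intrinsic balls of radius $r\le 1$ have area at least $\frac34r^2$. All constants below
are universal.

The exponential map of $M$ at $X(x)$ is a local diffeomorphism on the unit ball $U$ of
$T_{X(x)}M$. Pull back the metric to $U$. By Jost and Karcher \cite{JoKa} there are
harmonic coordinates on a ball of radius $r_1$ about the origin of $U$, in which the
metric and its inverse are bounded in $C^{1,1/2}$.

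The exponential map of the sphere at $x$ is an immersion on the unit disc of $T_x\Sp^2$.
Its composition with $X$ lifts along radial segments to an immersion of this disc in $U$,
taking the origin to the origin. The lift has $|B|\le 1$, and the Christoffel symbols are
bounded. So after a rotation of the harmonic coordinates, the lift contains the graph of
a function $w$ over a disc of radius $r_2$ about $0$ in $\R^2$, passing through the
origin, with $\Vert w\Vert_{C^2}\le C$.

The formula for the mean curvature of a graph is an equation
\begin{equation*}
\sum\nolimits_{i,j}\alpha^{ij}\,\partial_i\partial_jw=\beta+H.
\end{equation*}
Here $\alpha^{ij}$ and $\beta$ are smooth functions of $\dd w$ and of the metric
coefficients and their first derivatives along the graph, and the equation is uniformly
elliptic. The functions $\alpha^{ij}$, $\beta$ and $H$ are bounded in $C^{0,1/2}$. By the
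interior Schauder estimates, $w$ is bounded in $C^{2,1/2}$ on the disc of radius
$\ha r_2$. Hence $|B|^2$ is bounded in $C^{0,1/2}$ there.

It follows that there is a universal $r_3\in(0,1]$ such that $|B|\ge\ha$ along every
geodesic of the sphere which starts at $x$ and has length at most $r_3$. That is,
$|B|\ge\ha$ on the intrinsic ball of radius $r_3$ about $x$. Therefore
\begin{equation*}
E\ge\int|B|^2\,\dd A\ge\tfrac14\cdot\tfrac34r_3^2,
\end{equation*}
where $E$ is the energy in the original metric. The theorem holds with
$\delta=\min\bigl(10^{-4},\frac18r_3^2\bigr)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anto} G. Antonelli, {\it Universal volume growth bounds from positive
intermediate curvature}, arXiv:2608.14507, 2026.

\bibitem{BBN} H. Bray, S. Brendle and A. Neves, {\it Rigidity of area-minimizing
two-spheres in three-manifolds}, Comm. Anal. Geom. 18 (2010), 821--830.

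\bibitem{BuZa} Yu.D. Burago and V.A. Zalgaller, {\it Geometric Inequalities},
Grundlehren der math. Wiss. 285, Springer-Verlag, 1988.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, {\it Asymptotic symmetry and local
behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl.
Math. 42 (1989), 271--297.

\bibitem{CaHe} G. Carron and M. Herzlich, {\it Conformally flat manifolds with
nonnegative Ricci curvature}, Compos. Math. 142 (2006), 798--810.

\bibitem{ChCo} J. Cheeger and T.H. Colding, {\it Lower bounds on Ricci curvature and the
almost rigidity of warped products}, Ann. Math. 144 (1996), 189--237.

\bibitem{ChGr1} J. Cheeger and D. Gromoll, {\it The splitting theorem for manifolds of
nonnegative Ricci curvature}, J. Diff. Geom. 6 (1971), 119--128.

\bibitem{ChGr2} J. Cheeger and D. Gromoll, {\it On the structure of complete manifolds of
nonnegative curvature}, Ann. Math. 96 (1972), 413--443.

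\bibitem{ChYa} S.-Y. Cheng and S.-T. Yau, {\it Hypersurfaces with constant scalar
curvature}, Math. Ann. 225 (1977), 195--204.

\bibitem{ChLi} O. Chodosh and C. Li, {\it Generalized soap bubbles and the topology of
manifolds with positive scalar curvature}, Ann. Math. 199 (2024), 707--740.

\bibitem{CLS} O. Chodosh, C. Li and D. Stryker, {\it Volume growth of 3-manifolds with
scalar curvature lower bounds}, arXiv:2207.13806, 2022.

\bibitem{ChSc} H.I. Choi and R. Schoen, {\it The space of minimal embeddings of a surface
into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985),
387--394.

\bibitem{DSS} A. Deruelle, F. Schulze and M. Simon, {\it Initial stability estimates for
Ricci flow and three dimensional Ricci-pinched manifolds}, arXiv:2203.15313, 2022.

\bibitem{Ge} J. Ge, {\it Heat kernel geometry and Gromov's volume growth conjecture},
arXiv:2608.13553, 2026.

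\bibitem{GrWu} R.E. Greene and H. Wu, {\it $C^\infty$ approximations of convex,
subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979),
47--84.

\bibitem{Grom} M. Gromov, {\it Four lectures on scalar curvature}, arXiv:1908.10612, 2019.

\bibitem{JoKa} J. Jost and H. Karcher, {\it Geometrische Methoden zur Gewinnung von
a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. 40 (1982), 27--77.

\bibitem{KoZh} B. Kong and X. Zhu, {\it Positive scalar curvature and volume growth},
arXiv:2608.14438, 2026.

\bibitem{LeTo} M.-C. Lee and P.M. Topping, {\it Three-manifolds with non-negatively
pinched Ricci curvature}, arXiv:2204.00504, 2022.

\bibitem{Liu} G. Liu, {\it 3-manifolds with nonnegative Ricci curvature}, Invent. Math.
193 (2013), 367--375.

\bibitem{Lott} J. Lott, {\it On 3-manifolds with pointwise pinched nonnegative Ricci
curvature}, Math. Ann. 388 (2024), 2787--2806.

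\bibitem{MuWa} O. Munteanu and J. Wang, {\it Sharp integral bound of scalar curvature on
3-manifolds}, arXiv:2505.10520, 2025.

\bibitem{Petr} A. Petrunin, {\it An upper bound for the curvature integral},
St. Petersburg Math. J. 20 (2009), 255--265.

\bibitem{ScYa} R. Schoen and S.-T. Yau, {\it Complete three-dimensional manifolds with
positive Ricci curvature and scalar curvature}, pages 209--228 in {\it Seminar on
Differential Geometry}, Ann. Math. Studies 102, Princeton, 1982.

\bibitem{Tale} G. Talenti, {\it Elliptic equations and rearrangements}, Ann. Scuola Norm.
Sup. Pisa 3 (1976), 697--718.

\bibitem{WXZ} G. Wei, G. Xu and S. Zhang, {\it Volume growth and positive scalar
curvature}, arXiv:2405.04001, 2024.

\bibitem{ZhuJ} J. Zhu, {\it Width estimate and doubly warped product}, Trans. A.M.S. 374
(2021), 1497--1511.

\bibitem{ZhuS} S.-H. Zhu, {\it The classification of complete locally conformally flat
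manifolds of nonnegative Ricci curvature}, Pacific J. Math. 163 (1994), 189--199.

\end{thebibliography}
\end{document}
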